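# Finite-Time Blow-Up for the Kuramoto–Sivashinsky Equation with a Dirichlet Boundary Condition

Claude

*Autonomous unpublished manuscript*

**Abstract**

This paper proves that the Kuramoto–Sivashinsky equation $\varphi_t+\Delta^2\varphi+\Delta\varphi+\frac12|\nabla\varphi|^2=0$ with boundary conditions $\varphi=\Delta\varphi=0$ has solutions that become unbounded in finite time, on every smooth bounded domain of every dimension. Global existence for this problem had been open even on an interval. Arbitrarily small data blow up if and only if the first Dirichlet eigenvalue of the domain is at most one. Blow-up is also obtained for clamped boundary conditions, and for the nonlinearity $|\nabla u|^p$ with any $p>1$; the previously known range was $p>2$. The results follow from a local estimate that uses only the Dirichlet condition on a small piece of the boundary, so they also rule out global stabilization by inputs acting elsewhere. The proof combines a moment of the state, whose kernel cancels the unknown boundary fluxes, with an extension of Wirtinger's inequality.

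## 1. Introduction

Global existence for the Kuramoto–Sivashinsky (KS) equation

$$\varphi_t+\Delta^2\varphi+\Delta\varphi+\tfrac12|\nabla\varphi|^2=0 \tag{1.1}$$

is a long-standing question in the theory of nonlinear parabolic Partial Differential Equations (PDEs). In one dimension, with periodic or Neumann conditions, the slope $\varphi_x$ obeys an energy estimate and all solutions are global [4,14]. In two dimensions, global results are available for thin domains or small data [2,17]; see [11] for further references. When the front $\varphi$ is attached to a wall,

$$\varphi=\Delta\varphi=0\quad\text{on }\partial\Omega, \tag{1.2}$$

the energy estimate is lost. Larios and Titi [12, Section 4] record that global existence for (1.1), (1.2) is open even in one dimension. We are not aware of a later solution.

The closest earlier results are of two kinds. Bellout, Benachour and Titi [3] proved blow-up for $u_t+\Delta^2u=|\nabla u|^p$ with the conditions (1.2) when $p>2$, which excludes the KS nonlinearity. For the KS nonlinearity itself, blow-up has been obtained under specially chosen boundary conditions [6,12,16]; in [12] the Dirichlet condition is paired with a third-order no-flux condition. The restriction $p>2$ is intrinsic to Kaplan's eigenfunction method [9], which needs the first eigenfunction, raised to the power $-1/(p-1)$, to be integrable. For the second-order equation $u_t-\Delta u=|\nabla u|^p$, the value $p=2$ is the true threshold for gradient blow-up [18].

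The present work answers the question in the negative and shows that the threshold for the fourth-order equation is $p=1$. The proof has a parallel in the Lyapunov construction of Karafyllis and Krstic [10] for reaction-diffusion PDEs, which has two ingredients:

- a moment $\langle k,u\rangle$, whose kernel is matched to the differential operator and to the boundary so that an unknown boundary flux cancels;
- a version of Wirtinger's inequality that contains this moment and closes the estimate.

We use two similar ingredients to prove growth instead of decay. Our kernel is an approximate solution of the stationary linear equation that vanishes to third order at the wall and is truncated at distance $\ell$ from it. The only boundary contribution that survives has the sign of an *anti-damping* term, with gain of order $\ell^{-3}$. Letting $\ell$ tend to zero in finite time gives the result. The absorption of error terms by the nonlinearity follows the test function method of Mitidieri and Pohozaev [13].

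The estimate is local, and this has a consequence for control. Local null controllability of (1.1), with $\varphi=0$ on the boundary and $\Delta\varphi$ as the input, is studied in [8,19]. We show that such results cannot be made global. For semilinear heat equations, an obstruction of this type was found in [5].

Section 2 states the results. Section 3 contains the local existence theory and an identity for moments. Section 4 gives the extension of Wirtinger's inequality, the construction of the kernels and the proofs. Section 5 lists what remains open.

**Notation.**

* For a function $u(t,x)$, $u[t]$ is its profile at time $t$. We write $\langle v,w\rangle=\int vw\,dx$, and $\|\cdot\|_r$ is the $L^r$ norm.
* A *density* is a non-negative function with integral one.
* For $p>1$, $p'=p/(p-1)$.
* $C$ denotes positive constants that may change from line to line, and $f\asymp g$ means $C^{-1}g\le f\le Cg$. In Section 4 these constants never depend on the solution, on $T$ or on the parameter $\ell$.
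* For a bounded, connected, smooth domain $\Omega$, $\lambda_1$ is the first Dirichlet eigenvalue of $-\Delta$, and $\phi>0$ is the corresponding eigenfunction with $\int_\Omega\phi\,dx=1$.

## 2. Problem Statement and Main Results

We study the PDE

$$u_t+\mathcal Au=|\nabla u|^p,\qquad \mathcal A:=\Delta^2+\lambda\Delta, \tag{2.1}$$

in an open set $\Omega\subset\mathbb R^n$, where $n\ge1$, $\lambda\in\mathbb R$ and $p>1$. The substitution $u=-\varphi/2$ turns (1.1) into (2.1) with $\lambda=1$, $p=2$. The boundary conditions are either hinged,

$$u=\Delta u=0\quad\text{on }\partial\Omega, \tag{2.2}$$

or clamped,

$$u=\partial_\nu u=0\quad\text{on }\partial\Omega. \tag{2.3}$$

Fix $r\in(n,+\infty)$ with $r\ge2$. Let $X$ be the space of functions in $W^{4,r}(\Omega)$ that satisfy the chosen boundary conditions. When $\Omega$ is bounded and smooth, each $u_0\in X$ generates a unique maximal solution on an interval $[0,t_{\max})$; see Proposition 3.1.

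**Theorem 2.1:** *Let $\Omega\subset\mathbb R^n$ be bounded and connected, with $C^\infty$ boundary, and let $p>1$, $\lambda\in\mathbb R$. There exist a density $k\in C^4(\bar\Omega)$ and constants $K,K_1>0$ such that the solution of (2.1) with initial condition $u_0\in X$ has $t_{\max}<+\infty$ in each of the following cases.*

**(a)** *The boundary conditions are (2.2) or (2.3), and $\langle k,u_0\rangle>K$. In this case*

$$t_{\max}\le\big(K/\langle k,u_0\rangle\big)^{p-1}. \tag{2.4}$$

**(b)** *The boundary conditions are (2.2), and $\langle\phi,u_0\rangle>K_1$.*

**(c)** *The boundary conditions are (2.2), $\lambda\ge\lambda_1$, $u_0\ne0$ and $\langle\phi,u_0\rangle\ge0$.*

*In all three cases $\limsup_{t\to t_{\max}^-}\|\nabla u[t]\|_\infty=+\infty$. If $p\le2$, then also*

$$\limsup_{t\to t_{\max}^-}\|u[t]\|_\infty=+\infty. \tag{2.5}$$

Theorem 2.1 rests on a local statement. Let $\Omega$ be any open set. Let $B$ be an open ball, centered on $\partial\Omega$, such that $\Gamma:=\partial\Omega\cap B$ is a $C^\infty$ hypersurface and $\Omega_0:=\Omega\cap B$ lies on one side of it. For $n=1$, $\Gamma$ is an endpoint.

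A *weak solution on $[0,T]$* is a function

$$u\in C^0([0,T];L^1(\Omega_0))\cap L^p(0,T;W^{1,p}(\Omega_0))$$

that satisfies (2.1) in the sense of distributions in $(0,T)\times\Omega_0$. This definition includes no boundary condition. The trace of $u[t]$ on $\Gamma$ exists for almost every $t$.

**Theorem 2.2:** *Let $p>1$ and $\lambda\in\mathbb R$. There exist a density $k$ of class $C^4$, with compact support in $\Omega_0\cup\Gamma$, and a constant $K>0$ with the following property. If $T>0$, $M\in\mathbb R$, and $u$ is a weak solution on $[0,T]$ with $u[t]\le M$ on $\Gamma$ for almost every $t$, then*

$$\langle k,u[0]\rangle\le M+K\max\big(1,T^{-1}\big)^{1/(p-1)}. \tag{2.6}$$

**Corollary 2.3:** *Let $k,K$ be as in Theorem 2.2, and let $\langle k,u_0\rangle>K$. Then no weak solution on $[0,1]$ satisfies $u[0]=u_0$ and $u=0$ on $\Gamma$. Moreover, for no $T>0$ is there a weak solution on $[0,T]$ with $u[0]=u_0$, $u=0$ on $\Gamma$ and $u[T]=0$.*

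**Remark 2.4: (a)** The ranges of $p$ and $\lambda$ in Theorem 2.1 are sharp. By Proposition 3.1, all solutions are global when $p=1$. Under (2.2), all small solutions are global when $\lambda<\lambda_1$.

**(b)** The singularity cannot be removed by passing to weak solutions. If $\langle k,u_0\rangle>K$, no weak solution with zero trace exists beyond the time in (2.4).

**(c)** Corollary 2.3 allows arbitrary inputs outside $\Omega_0$, on $\partial\Omega\setminus\Gamma$, and in the second boundary condition on $\Gamma$. None of them achieves global stabilization or global null controllability. For instance, on an interval with $u(t,0)=0$, the three remaining boundary inputs cannot prevent a finite escape time.

**(d)** The following computation explains the mechanism; it is not used in the proofs. Suppose that $u''''=|u'|^p$ on a half-line and that the derivatives of $u$ decay quickly. Multiplication by $x^3$ gives

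$$6\big(u(0)-u(\infty)\big)=\int_0^\infty x^3|u'|^p\,dx\ge0 .$$

So no steady boundary layer can keep the wall value below the interior value. For $-u''=|u'|^p$, multiplication by $x$ gives the opposite sign.

**Example 2.5:** Consider (1.1), (1.2) on $(0,L)$, where $\lambda_1=\pi^2/L^2$. If $L\ge\pi$, every nonzero $\varphi_0\in X$ with

$$\int_0^L\varphi_0(x)\sin(\pi x/L)\,dx\le0$$

generates a solution that becomes unbounded in finite time. This applies to $\varphi_0=-\varepsilon\sin(\pi x/L)$ for every $\varepsilon>0$. If $L<\pi$, the same initial condition gives a global solution for small $\varepsilon$ and blow-up for large $\varepsilon$.

The same dichotomy holds in higher dimensions, with $\varphi_0=-\varepsilon\phi$. The critical radius is $j_{0,1}\approx2.405$ for a disc and $\pi$ for a three-dimensional ball. ◁

## 3. Existence, Uniqueness and an Identity for Moments

We first collect what is needed from the standard theory. Let $\Omega$ be bounded and smooth. The operator $\mathcal A$ with domain $X$ is sectorial in $L^r(\Omega)$, by the resolvent estimates of [1]. Let $Y$ be its fractional power space of order $3/4$. By [7, Theorem 1.6.1] and Sobolev's theorem,

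$$X\subset Y\subset W^{2,r}(\Omega)\subset C^1(\bar\Omega),$$

with continuous embeddings.

**Proposition 3.1:** *Let $p\ge1$ and $u_0\in X$. Problem (2.1), with (2.2) or (2.3), has a unique maximal solution*

$$u\in C^0([0,t_{\max});Y)\cap C^1((0,t_{\max});L^r(\Omega)),\qquad u[0]=u_0,\quad u[t]\in X .$$

*We have $t_{\max}=+\infty$ in each of the following cases:*

**(i)** *$p=1$;*

**(ii)** *$\|\nabla u[t]\|_\infty$ is bounded on $[0,t_{\max})$;*

**(iii)** *$p\le2$ and $\|u[t]\|_\infty$ is bounded on $[0,t_{\max})$;*

**(iv)** *$p>1$, the boundary conditions are (2.2), $\lambda<\lambda_1$, and $\|u_0\|_Y$ is sufficiently small.*

**Proof:** The map $F(u)=|\nabla u|^p$ from $Y$ to $L^r(\Omega)$ is Lipschitz on bounded sets. By [7, Theorems 3.3.3 and 3.3.4], there is a unique maximal solution, and $\|u[t]\|_Y$ is unbounded if $t_{\max}<+\infty$.

In cases (i)–(iii) we have

$$\|F(u[t])\|_r\le C(1+\|u[t]\|_Y) \tag{3.1}$$

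along the solution. This is immediate in (i) and (ii). In (iii) it follows from $|\nabla u|^p\le1+|\nabla u|^2$ and the Gagliardo–Nirenberg inequality $\|\nabla u\|_{2r}^2\le C\|u\|_\infty\|u\|_{W^{2,r}}$ [15].

If $t_{\max}<+\infty$, the variation of constants formula and (3.1) give

$$\|u[t]\|_Y\le C+C\int_0^t(t-\tau)^{-3/4}\|u[\tau]\|_Y\,d\tau .$$

The singular Gronwall lemma [7, Lemma 7.1.1] then bounds $\|u[t]\|_Y$, a contradiction.

In case (iv), the spectrum of $\mathcal A$ consists of the numbers $\lambda_j(\lambda_j-\lambda)>0$, where the $\lambda_j$ are the Dirichlet eigenvalues of $-\Delta$. Also $\|F(u)\|_r\le C\|u\|_Y^p$. The principle of linearized stability [7, Theorem 5.1.1] applies. ◁

The solutions of Proposition 3.1 are weak solutions, with zero trace, on every $[0,T]$ with $T<t_{\max}$.

We now return to the local setting of Theorem 2.2. A function $\kappa\in C^4(\Omega_0\cup\Gamma)$ is called *admissible* if it has compact support in $\Omega_0\cup\Gamma$ and vanishes on $\Gamma$ together with its derivatives of order at most two. The next lemma shows that the moments with admissible kernels involve no boundary flux.

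**Lemma 3.2:** *Let $u$ be a weak solution on $[0,T]$, and let $T'\le T$. Let $t\mapsto\kappa[t]$, $t\in[0,T']$, be a continuous, piecewise $C^1$ curve in $C^4$, consisting of admissible functions supported in a fixed compact subset of $\Omega_0\cup\Gamma$. Then $m(t)=\langle\kappa[t],u[t]\rangle$ is absolutely continuous and, for almost every $t$,*

$$\dot m=\langle\kappa_t,u\rangle+\int_{\Omega_0}\kappa|\nabla u|^p\,dx+\int_{\Omega_0}\nabla(\Delta\kappa+\lambda\kappa)\cdot\nabla u\,dx. \tag{3.2}$$

**Proof:** Denote the sum of the last two terms by $\mathcal F(\kappa,u)$. First let $\kappa$ be independent of time. We claim that

$$\langle\kappa,u[t_2]\rangle-\langle\kappa,u[t_1]\rangle=\int_{t_1}^{t_2}\mathcal F(\kappa,u[t])\,dt. \tag{3.3}$$

If $\kappa$ has compact support in $\Omega_0$, this follows from the definition of a weak solution.

In general, let $\delta$ be the distance to $\Gamma$. Fix $\theta\in C^\infty(\mathbb R;[0,1])$ with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,+\infty)$, and put $\kappa_\varepsilon=(1-\theta(\delta/\varepsilon))\kappa$. Admissibility gives $|\nabla^j\kappa|\le C\delta^{3-j}$ for $j\le3$. Hence the derivatives of $\kappa_\varepsilon$ of order at most three are bounded uniformly for small $\varepsilon$, and they converge pointwise in $\Omega_0$ to those of $\kappa$. Dominated convergence gives (3.3).

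For a time-dependent kernel, take a partition $(\tau_i)$ of $[t_1,t_2]$. By (3.3),

$$m(t_2)-m(t_1)=\sum_i\big\langle\kappa[\tau_{i+1}]-\kappa[\tau_i],u[\tau_{i+1}]\big\rangle+\sum_i\int_{\tau_i}^{\tau_{i+1}}\mathcal F(\kappa[\tau_i],u[t])\,dt .$$

Let the mesh tend to zero. Continuity of $u$ in $L^1$ and of $\kappa$ in $C^3$ gives the integrated form of (3.2). ◁

## 4. Proof of Main Results

The proofs use four auxiliary results. The first is an elementary weighted form of Wirtinger's inequality. We call a function on an interval *unimodal* if it is non-decreasing up to some point and non-increasing after it; monotone functions are included.

**Proposition 4.1:** *Let $Q=I_1\times\dots\times I_n$ be a product of open intervals of length at most $2$. Let $g(z)=\prod_i g_i(z_i)$, where each $g_i$ is positive, bounded, continuous and unimodal on $I_i$. If $v\in W^{1,1}_{\rm loc}(Q)$ and $gv\in L^1(Q)$, then*

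$$\int_Qg\,|v-\bar v|\,dz\le4\sum_{i=1}^n\int_Qg\,|\partial_iv|\,dz,\qquad \bar v:=\frac{\int_Q gv\,dz}{\int_Q g\,dz}. \tag{4.1}$$

**Proof:** Let $n=1$. Denote by $G_-(\tau)$ and $G_+(\tau)$ the integrals of $g$ to the left and to the right of $\tau$, and let $G=G_-+G_+$. Then

$$\int g|v-\bar v|\le\frac1G\iint g(z)g(z')|v(z)-v(z')|\,dz\,dz'\le\frac2G\int G_-(\tau)G_+(\tau)|v'(\tau)|\,d\tau .$$

By unimodality, one of $G_\pm(\tau)$ is at most $2g(\tau)$. The other is at most $G$. This proves (4.1) for $n=1$.

For general $n$, let $E_i$ be the average in the variable $z_i$ with weight $g_i$. Each $E_i$ is a contraction of $L^1(g\,dz)$, and

$$v-\bar v=\sum_iE_1\cdots E_{i-1}(v-E_iv).$$

Apply the one-dimensional inequality to each $v-E_iv$. ◁

We next introduce coordinates near the wall. Let $\gamma:[-1,1]^{n-1}\to\Gamma$ be a smooth parametrization of a small part of $\Gamma$, and let $e(y)$ be the inward unit normal at $\gamma(y)$. Choose $s_0\in(0,1]$ so small that

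$$(y,s)\mapsto x=\gamma(y)+s\,e(y)$$

is a diffeomorphism from $[-1,1]^{n-1}\times[0,s_0]$ into $\Omega_0\cup\Gamma$, with $s=\operatorname{dist}(x,\partial\Omega)$. In these coordinates $\Delta$ is the sum of $\partial_s^2$, a smooth multiple of $\partial_s$, and a second-order operator in $y$. Hence

$$\mathcal A=\partial_s^4+\sum_{j\le3,\ j+|\beta|\le4}c_{j\beta}(y,s)\,\partial_s^j\partial_y^\beta, \tag{4.2}$$

with smooth coefficients. Put

$$\zeta(y)=\prod_{i=1}^{n-1}(1-y_i^2),\qquad s=s_0\,\zeta(y)\,\xi,\qquad (y,\xi)\in Q:=(-1,1)^{n-1}\times(0,1).$$

For $n=1$ the variable $y$ is absent, $\zeta=1$, and integration over $\Gamma$ means evaluation at the endpoint.

The image of $Q$ is an open cap $S\subset\Omega_0$ with its base on $\Gamma$. The map $(y,\xi)\mapsto x$ is smooth on $\bar Q$, and

$$dx\asymp\zeta\,dy\,d\xi,\qquad |\nabla_{y,\xi}v|\le C|\nabla v| . \tag{4.3}$$

Fix an integer $q\ge4p'+1$, so that $q\ge6$. For $0<\ell\le1/(2q)$, define on $S$

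$$\mu_\ell(\xi)=\min(1,\xi/\ell)^3,\qquad w_\ell=\zeta^{q-4}(1-\xi)^{q-4}\mu_\ell,\qquad W_\ell=\big(1+\ell^{-1}\mathbf 1_{\{\xi\le2\ell\}}\big)w_\ell, \tag{4.4}$$

and extend $w_\ell$ and $W_\ell$ by zero outside $S$. Both have integrals bounded independently of $\ell$.

**Proposition 4.2 (Extension of Wirtinger's inequality):** *For every $C_0>0$ there exists $C>0$ with the following property. If $0<\ell\le1/(2q)$, $\kappa$ is a density with $\kappa\le C_0w_\ell$, and $v\in W^{1,1}(\Omega_0)$, then*

$$\int W_\ell\,\big|v-\langle\kappa,v\rangle\big|\,dx\le C\int w_\ell\,|\nabla v|\,dx. \tag{4.5}$$

**Proof:** Let $I=\int w_\ell|\nabla v|\,dx$. By (4.3),

$$w_\ell\,dx\asymp\zeta^{q-3}(y)\,g_n(\xi)\,dy\,d\xi,\qquad g_n(\xi)=\mu_\ell(\xi)(1-\xi)^{q-4}.$$

The function $g_n$ increases on $(0,\ell)$, because $\ell<3/(q-1)$, and decreases on $(\ell,1)$. The factors of $\zeta^{q-3}$ are also unimodal. Proposition 4.1 and (4.3) therefore give a number $\bar v$ with $\int w_\ell|v-\bar v|\,dx\le CI$.

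Since $\kappa$ is a density and $\kappa\le C_0w_\ell$, we get $|\langle\kappa,v\rangle-\bar v|\le CI$. Hence $f=v-\langle\kappa,v\rangle$ satisfies

$$\int w_\ell|f|\,dx\le CI. \tag{4.6}$$

It remains to treat the layer $\xi\le2\ell$, which is contained in $\{\xi<1/4\}$. For $\xi\le\tau\le1/2$ we have $g_n(\xi)\le\mu_\ell(\tau)\le2^qg_n(\tau)$. For $\xi\le2\ell$ and $\xi'\in(1/4,1/2)$, write

$$f(y,\xi)=f(y,\xi')-\int_\xi^{\xi'}\partial_\xi f(y,\tau)\,d\tau$$

and average over $\xi'$. For almost every $y$ this gives

$$g_n(\xi)|f(y,\xi)|\le2^{q+2}\int_0^1g_n(\tau)\big(|f|+|\partial_\xi f|\big)(y,\tau)\,d\tau .$$

Multiply by $\ell^{-1}\zeta^{q-3}$, and integrate over $\xi\in(0,2\ell)$ and over $y$. Using (4.3) and (4.6), we obtain

$$\ell^{-1}\int_{\{\xi\le2\ell\}}w_\ell|f|\,dx\le CI .$$

Together with (4.6), this proves (4.5). ◁

The next proposition constructs the kernels.

**Proposition 4.3:** *There exist $\ell_0\in(0,1/(2q)]$, $c_0>0$ and admissible densities $k_\ell$, $0<\ell\le\ell_0$, supported in $\bar S$, such that $\ell\mapsto k_\ell$ is a $C^1$ curve in $C^4$ and*

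$$k_\ell\asymp\zeta^4(1-\xi)^4w_\ell\ \text{ on }S,\qquad |\mathcal Ak_\ell|\le C\ell^{-3}W_\ell,\qquad |\partial_\ell k_\ell|\le CW_\ell. \tag{4.7}$$

*Moreover, $\partial_s(\Delta k_\ell+\lambda k_\ell)=\partial_s^3k_\ell\ge0$ on $\Gamma$, and*

$$\Lambda_\ell:=\int_\Gamma\partial_s^3k_\ell\,d\sigma\ge c_0\,\ell^{-3}. \tag{4.8}$$

**Proof:** *Step 1: the operator in the variables $(y,\xi)$.* Let $b\in C^\infty(\bar Q)$ and $j\ge1$. Taking the derivatives on the left in the coordinates $(y,s)$, we have

$$\partial_s(\zeta^jb)=s_0^{-1}\zeta^{j-1}\partial_\xi b,\qquad 
\partial_{y_i}(\zeta^jb)=\zeta^{j-1}\Big(\zeta\,\partial_{y_i}b+(\partial_{y_i}\zeta)\,(jb-\xi\partial_\xi b)\Big). \tag{4.9}$$

Each derivative lowers the power of $\zeta$ by one. Only $\partial_s$ lowers the order of vanishing at $\xi=0$. By (4.2),

$$\mathcal A(\zeta^qb)=\zeta^{q-4}\mathcal Bb,$$

where $\mathcal B$ is a fourth-order differential operator with coefficients in $C^\infty(\bar Q)$. Furthermore, for every integer $j\ge3$,

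$$\mathcal B(\xi^jb)=s_0^{-4}j(j-1)(j-2)(j-3)\,\xi^{j-4}b+\xi^{j-3}\tilde b \tag{4.10}$$

for some $\tilde b\in C^\infty(\bar Q)$. The first term is absent when $j=3$.

*Step 2: an approximate stationary solution.* Let $\rho_3=\xi^3$. By (4.10), $\mathcal B\rho_3\in C^\infty(\bar Q)$. For $j=4,5,6$, given $\mathcal B\rho_{j-1}=\xi^{j-4}b$ with $b\in C^\infty(\bar Q)$, define

$$\rho_j=\rho_{j-1}-\frac{s_0^4\,\xi^jb}{j(j-1)(j-2)(j-3)} .$$

By (4.10), $\mathcal B\rho_j$ is $\xi^{j-3}$ times a smooth function. Thus $\rho:=\rho_6$ satisfies

$$\rho=\xi^3(1+\xi a),\quad a\in C^\infty(\bar Q),\qquad |\mathcal B\rho|\le C\xi^3. \tag{4.11}$$

Choose $\ell_0\le1/(2q)$ with $4\ell_0\max|a|\le1$.

*Step 3: truncation.* With $\theta$ as in the proof of Lemma 3.2, set

$$b_\ell=\theta(\xi/\ell)\,\ell^{-3}\rho+\big(1-\theta(\xi/\ell)\big)(1-\xi)^q,\qquad N_\ell=\int_S\zeta^qb_\ell\,dx .$$

Define $k_\ell=N_\ell^{-1}\zeta^qb_\ell$ on $S$, and $k_\ell=0$ elsewhere in $\Omega_0$.

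On $\{\xi\le2\ell\}$ we have $\frac12\le1+\xi a\le\frac32$ and $(1-\xi)^q\ge\frac14$. Hence $b_\ell\asymp\mu_\ell(1-\xi)^q$ on $Q$. It follows that $N_\ell\asymp1$ and that the first relation in (4.7) holds.

Fix $\ell$. By (4.9), the derivatives of $k_\ell$ in $x$ of order at most four are bounded by a multiple of $\zeta^{q-4}(1-\xi)^{q-4}$. They tend to zero at the top and at the rim of the cap, so the extension by zero is of class $C^4$ up to $\Gamma$. The same argument applies to the derivatives of $\zeta^qb_\ell$ with respect to $\ell$, and gives the $C^1$ dependence on $\ell$. Since $b_\ell=\ell^{-3}\rho$ near $\xi=0$, the function $k_\ell$ is admissible.

*Step 4: estimates.* By (4.11) and the definition of $b_\ell$,

$$|\mathcal Bb_\ell|\le
\begin{cases}
C\mu_\ell, & \xi\le\ell,\\
C\ell^{-4}, & \ell\le\xi\le2\ell,\\
C(1-\xi)^{q-4}, & \xi\ge2\ell .
\end{cases}$$

This gives the second relation in (4.7). Next, $|\partial_\ell b_\ell|\le C\ell^{-1}\mu_\ell\mathbf 1_{\{\xi\le2\ell\}}$. Therefore $|dN_\ell/d\ell|\le C$, and the third relation follows.

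Finally, $k_\ell$, $\partial_sk_\ell$ and $\partial_s^2k_\ell$ vanish on $\Gamma$, and so do their tangential derivatives. On the base of the cap we thus have

$$\partial_s(\Delta k_\ell+\lambda k_\ell)=\partial_s^3k_\ell=6N_\ell^{-1}(s_0\ell)^{-3}\zeta^{q-3},$$

and both derivatives vanish on the rest of $\Gamma$. This proves (4.8). ◁

We can now derive the differential inequality on which both theorems depend.

**Proposition 4.4:** *Let $u$ be a weak solution on $[0,T]$ with $u[t]\le0$ on $\Gamma$ for almost every $t$. Let $\ell:[0,T)\to(0,\ell_0]$ be continuous and piecewise $C^1$, and put $m(t)=\langle k_{\ell(t)},u[t]\rangle$. Then $m$ is locally absolutely continuous on $[0,T)$ and, for almost every $t$,*

$$\dot m\ge\Lambda_\ell\,m+\int k_\ell|\nabla u|^p\,dx-C\big(\ell^{-3}+|\dot\ell|\big)\int w_\ell|\nabla u|\,dx. \tag{4.12}$$

*Consequently,*

$$\dot m\ge\Lambda_\ell\,m-C\big(\ell^{-3}+|\dot\ell|\big)^{p'}. \tag{4.13}$$

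**Proof:** Apply Lemma 3.2 with $\kappa[t]=k_{\ell(t)}$. Every $k_\ell$ is a density, so $\partial_\ell k_\ell$ has integral zero. By (4.7),

$$|\langle\kappa_t,u\rangle|=|\dot\ell|\,\big|\langle\partial_\ell k_\ell,u-m\rangle\big|\le C|\dot\ell|\int W_\ell|u-m|\,dx .$$

In the last term of (3.2), replace $\nabla u$ by $\nabla(u-m)$ and integrate by parts. The outward normal derivative on $\Gamma$ is $-\partial_s$. By Proposition 4.3 and the assumption $u\le0$ on $\Gamma$,

$$\begin{aligned}
\int\nabla(\Delta k_\ell+\lambda k_\ell)\cdot\nabla u\,dx
&=\int_\Gamma(m-u)\,\partial_s^3k_\ell\,d\sigma-\int(u-m)\,\mathcal Ak_\ell\,dx\\
&\ge\Lambda_\ell\,m-C\ell^{-3}\int W_\ell|u-m|\,dx .
\end{aligned}$$

Since $k_\ell\le Cw_\ell$, Proposition 4.2 applies with $\kappa=k_\ell$. This gives (4.12).

For every $\Theta\ge0$, Young's inequality gives, on $S$,

$$\Theta\,w_\ell|\nabla u|\le k_\ell|\nabla u|^p+\Theta^{p'}w_\ell^{p'}k_\ell^{1-p'} .$$

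By (4.4), (4.7) and the choice of $q$,

$$w_\ell^{p'}k_\ell^{1-p'}\le C\big(\zeta(1-\xi)\big)^{q-4p'}\le C .$$

Take $\Theta=C(\ell^{-3}+|\dot\ell|)$, with the constant from (4.12), to obtain (4.13). ◁

**Remark 4.5:** A fixed value of $\ell$ gives only exponential growth of a large moment. Blow-up comes from the fact that the gain $\Lambda_\ell$ can be made non-integrable in time. This is possible because the constant in (4.5) does not depend on $\ell$.

**Proof of Theorem 2.2:** Let $k=k_{\ell_0}$. Since $u-M$ is also a weak solution, we may assume that $M=0$. By restricting the time interval, we may assume that $T\le1$. Define

$$\beta=\max\big(\ell_0^{-3},\,p'/c_0\big),\qquad 
\ell(t)=\max\left\{\ell_0\Big(1-\frac{2t}T\Big),\ \Big(\frac{T-t}{\beta}\Big)^{1/3}\right\},\quad t\in[0,T).$$

This function is continuous and piecewise $C^1$. It takes values in $(0,\ell_0]$, and $\ell(0)=\ell_0$. Moreover,

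$$\ell^{-3}\le\frac{\beta}{T-t},\ \text{ with equality for }t\ge T/2,\qquad |\dot\ell|\le\frac C{T-t}. \tag{4.14}$$

Let $E(t)=\exp\big(-\int_0^t\Lambda_{\ell(\tau)}\,d\tau\big)$. For $t\ge T/2$, (4.8) and (4.14) give $\Lambda_{\ell(t)}\ge p'/(T-t)$. Therefore

$$E(t)\le\Big(\frac{2(T-t)}T\Big)^{p'}. \tag{4.15}$$

Inequality (4.15) also holds for $t\le T/2$, because $E\le1$. Combining (4.13), (4.14) and (4.15), we get

$$\frac d{dt}(Em)\ge-C\,E(t)\,(T-t)^{-p'}\ge-CT^{-p'} .$$

Hence, for every $t<T$,

$$\langle k,u[0]\rangle=m(0)\le E(t)m(t)+CT^{1-p'} .$$

The kernels $k_\ell$ are uniformly bounded and $u\in C^0([0,T];L^1(\Omega_0))$, so $m$ is bounded. By (4.15), $E(t)m(t)\to0$ as $t\to T^-$. Since $p'-1=1/(p-1)$, estimate (2.6) follows. ◁

**Proof of Corollary 2.3:** The first statement is (2.6) with $T=1$ and $M=0$. If $u[T]=0$, extend $u$ by zero for $t>T$. Identity (3.3) holds across $t=T$, so the extension is a weak solution on $[0,\max(1,T)]$. This contradicts the first statement. ◁

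**Proof of Theorem 2.1:** Choose any boundary patch $\Gamma$, and take $k$ and $K$ from Theorem 2.2. Once $t_{\max}<+\infty$ is established, the statements on the norms follow from Proposition 3.1 (ii) and (iii).

*Case (a).* For every $T<t_{\max}$, estimate (2.6) holds with $M=0$. Since $\langle k,u_0\rangle>K$, it forces $T<1$ and $T\le(K/\langle k,u_0\rangle)^{p-1}$. This proves (2.4).

*Preparation for cases (b) and (c).* We claim that

$$\int_\Omega\phi\,\big|v-\langle\phi,v\rangle\big|\,dx\le C\int_\Omega\phi\,|\nabla v|\,dx\qquad\text{for all }v\in C^1(\bar\Omega). \tag{4.16}$$

By Hopf's lemma, $\phi\asymp\operatorname{dist}(\cdot,\partial\Omega)$. Cover $\Omega$ by finitely many open sets $U_i\subset\Omega$, each of which is either a small cube where $\phi\asymp1$ or a box in normal coordinates where $\phi\asymp s$. Let $J=\int_\Omega\phi|\nabla v|\,dx$. Proposition 4.1 gives numbers $v_i$ with

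$$\int_{U_i}\phi\,|v-v_i|\,dx\le CJ .$$

If $U_i$ and $U_j$ overlap, integration over their intersection gives $|v_i-v_j|\le CJ$. Since $\Omega$ is connected, this bound holds for all pairs $i,j$. Thus $\int_\Omega\phi|v-v_1|\,dx\le CJ$, which implies (4.16).

Now assume (2.2), and suppose that $t_{\max}=+\infty$. Put

$$h(t)=\langle\phi,u[t]\rangle,\qquad m(t)=\langle k,u[t]\rangle,\qquad P(t)=\int_\Omega\phi\,|\nabla u[t]|^p\,dx .$$

Both $u$ and $\phi$ satisfy (2.2), so integration by parts gives

$$\dot h=\lambda_1(\lambda-\lambda_1)\,h+P. \tag{4.17}$$

By (4.4) and (4.7), $k\le Cw_{\ell_0}$ and $w_{\ell_0}\le C\zeta\xi\le C\phi$ on $S$. Jensen's inequality and (4.16) then give

$$\int w_{\ell_0}|\nabla u|\,dx\le CP^{1/p},\qquad |m-h|\le C_1P^{1/p}, \tag{4.18}$$

for a constant $C_1$ that does not depend on the solution. Theorem 2.2, applied on $[t,t+1]$, gives

$$m(t)\le K\quad\text{for all }t\ge0. \tag{4.19}$$

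*Case (b).* By (4.17), (4.18) and (4.19), whenever $h\ge K$ we have

$$\dot h\ge-\lambda_1|\lambda-\lambda_1|\,h+C_1^{-p}(h-K)^p .$$

Since $p>1$, there is $K_1>K$ such that the right-hand side is at least $\frac12C_1^{-p}(h-K)^p$ for all $h\ge K_1$. If $h$ exceeded $K_1$ at some time, it would tend to infinity in finite time. Hence every global solution satisfies

$$h(t)\le K_1\quad\text{for all }t\ge0. \tag{4.20}$$

Taking $t=0$ proves (b).

*Case (c).* Suppose again that $t_{\max}=+\infty$. The function $u_0$ is nonzero and vanishes on $\partial\Omega$, so $P(0)>0$. Since $h(0)\ge0$ and $\lambda\ge\lambda_1$, equation (4.17) shows that $h$ is non-decreasing, that $h(t)>0$ for $t>0$, and that $\dot h\ge P$. By (4.20),

$$\int_0^\infty P\,dt\le K_1 .$$

Use (4.12) with $\ell\equiv\ell_0$, together with (4.18). This gives

$$\dot m\ge\Lambda_{\ell_0}h-CP^{1/p}.$$

Integrating from $1$ to $t$ and using Hölder's inequality, we obtain

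$$m(t)\ge m(1)+\Lambda_{\ell_0}h(1)\,(t-1)-CK_1^{1/p}(t-1)^{1/p'} .$$

Since $h(1)>0$ and $1/p'<1$, the right-hand side tends to $+\infty$. This contradicts (4.19) and proves (c). ◁

## 5. Concluding Remarks

The KS equation (1.1) with the boundary conditions (1.2) is not globally well posed in any dimension. The Dirichlet condition is enough to cause the failure: imposed on an arbitrarily small smooth piece of the wall, it excludes global solutions for large data, whatever is done with the other boundary values. A moment with a suitably matched kernel and a Wirtinger-type inequality, which give stabilization in [10], give here an obstruction to it.

Several questions remain open. The argument needs a wall, so it does not decide global regularity for $n\ge2$ with periodic or Neumann conditions. It does not determine the rate, the profile or the location of the singularity. It would also be interesting to describe the set of global solutions when $\lambda\ge\lambda_1$. By Theorem 2.1 (c), every nonzero point of that set lies in the half-space $\langle\phi,u\rangle<0$.
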